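\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath,amsthm}
\usepackage{mathrsfs}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\bf\Large Monotonicity and stability for vortex-rings with prescribed impulse}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent
{\sc Abstract}.-
A monotonicity formula for the wake is used to prove orbital stability of
steady vortex-rings given by Benjamin's variational principle in $\RR^3$,
for every bounded, compactly supported profile and every impulse.
Hill's spherical vortex is a special case.
The perturbation of the relative vorticity need only be bounded and small in
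$L^1$, so its impulse and energy may be arbitrarily large, and it may take both
signs.
For non-negative vorticity stability holds for all time.
If a negative circulation $\eta$ is present, stability holds for a time of order
$\eta^{-2}$, and for all time unless the negative vorticity is stretched to a
size of order $\eta^{-1}$.

\bigskip

\noindent
{\sc R\'{e}sum\'{e}}.-
Une formule de monotonie pour le sillage permet d'\'{e}tablir la stabilit\'{e}
orbitale d'anneaux tourbillonnaires issus du principe variationnel de Benjamin,
dont le tourbillon de Hill.
La perturbation est seulement suppos\'{e}e born\'{e}e et petite dans $L^1$.
La stabilit\'{e} vaut pour tout temps si le tourbillon est positif.
En pr\'{e}sence d'une circulation n\'{e}gative $\eta$, elle vaut pendant un temps
d'ordre $\eta^{-2}$, et pour tout temps si le tourbillon n\'{e}gatif n'atteint pas
une taille d'ordre $\eta^{-1}$.

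\bigskip

\section{Introduction.}

Benjamin \cite{TBB} proposed that steady vortex-rings should be found by
maximising kinetic energy among the rearrangements of a given relative vorticity
having a given impulse, and that their stability should follow from this
characterisation.
Burton \cite{GRB:CS} proved such a stability theorem for the planar analogue,
when the impulse is large and the perturbed vorticity is non-negative.
Here we treat the three-dimensional problem itself, at every impulse, for
axisymmetric flows without swirl.

The stability theorems for vortex-rings known to us make two demands on the
perturbation: the vorticity must stay non-negative, and the impulse must change
very little.
We remove the second demand completely and relax the first.
For Hill's vortex $\xi_H$ the result reads as follows.
Given $A$ and $\eps$ there is a $\delta>0$ such that, if the relative vorticity
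$\xi$ satisfies
\[
\|\xi(0)\|_\infty\le A, \qquad \|\xi(0)-\xi_H\|_1<\delta ,
\]
and if $\eta$ is the integral of the negative part of $\xi(0)$, then $\xi(t)$ lies
within $\eps$ in $L^1$ of a translate of $\xi_H$ for $|t|\le\delta\eta^{-2}$.
When $\eta=0$ this means for all time.
When $\eta>0$ the conclusion also holds for as long as the negative vorticity
has magnitude at most $\delta/\eta$.
Thus a two-signed perturbation can destroy the ring only after vortex stretching
has amplified it by a very large factor.
The general statements are in Subsection \ref{results}.

We do not prove unconditional stability for all time when $\eta>0$, and we do not
know whether it is true; the obstacle is described in Subsection \ref{method}.
Nor do we address uniqueness of maximisers, so in general it is a set of rings
that is shown to be stable.

\subsection{Formulation.}

Points of the meridional half-plane $\Pi$ are written $x=(z,r)$ with $r>0$, and we
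put
\[
\rho=|x|, \qquad y=r^2/2, \qquad \rd\nu=r\rd r\rd z=\rd y\rd z .
\]
Integrals and $L^p$-norms on $\Pi$ are taken with respect to $\nu$.
A prime indicates evaluation at a second point $x'$, and $d=|x-x'|$.
The azimuthal vorticity is $r\xi$, where $\xi$ is the {\em relative vorticity},
and $\int\xi$ is the {\em circulation}.
We write $\xi=\xi_+-\xi_-$ with $\xi_\pm\ge0$.
The Stokes stream function is $\psi=\sG\xi=\int G(\cdot,x')\xi'\rd\nu'$, where
\begin{equation}
G(x,x')=\frac{\sqrt{rr'}}{2\pi}F\left(\frac{d^2}{rr'}\right), \qquad
F(s)=\int_0^\pi\frac{\cos\vartheta\rd\vartheta}{\sqrt{s+2-2\cos\vartheta}} ,
\label{eqG}
\end{equation}
so that $-r^{-2}\psi_{zz}-\psi_{yy}=\xi$.
The velocity and the vorticity equation are
\begin{equation}
u=u[\xi]=(u^z,u^r)=\left(\frac{\psi_r}{r},-\frac{\psi_z}{r}\right), \qquad
\partial_t\xi+u\cdot\nabla\xi=0 .
\label{eqV}
\end{equation}
Apart from a factor $2\pi$, the kinetic energy and the impulse are
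\[
E(\xi)=\frac12\int\xi\,\sG\xi=\frac12\int|u[\xi]|^2, \qquad I(\xi)=\int y\,\xi .
\]
If $\zeta=\varphi(\sG\zeta-Wy)$ for some function $\varphi$, then $\zeta(z-Wt,r)$
solves \eqref{eqV} and represents a steady ring of speed $W$.

\subsection{Background.}

The variational approach to stability goes back to Arnol$'$d \cite{VIA}.
Existence of rings of prescribed impulse was studied by Friedman and Turkington
\cite{FT} and, in rearrangement classes, by Burton \cite{GRB:VR}.
The planar stability theory was begun by Burton, Lopes and Lopes \cite{BLL}.
Choi \cite{Choi} proved that Hill's vortex is stable when the perturbed $\xi$ is
non-negative and the perturbation is small in $L^1$, in $L^2$ and in $L^1$ with
weight $r^2$.
Results of the same kind for other rings are in \cite{AW,CLQZZ,CQYZZ,CQZZ}.
In all of these works conservation of impulse serves as a bound for
$\int y|\xi|$.

Burton \cite{GRB:CS} pointed out that this method says nothing about two-signed
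vorticity.
The first result without a sign condition is due to Abe, Choi, Jeong and Qin
\cite{ACJQ}.
They treat Lamb's planar dipole, for bounded perturbations that are small in
$L^2$ and in weighted $L^1$-norms, and they suggest Hill's vortex as a further
problem.
Their argument follows fluid particles, and depends on the fact that in the plane
a bounded vorticity of small mass induces a small velocity.
This fails for rings, because $r\xi$ grows when particles move away from the
axis.
For two-signed axisymmetric flows such growth does occur and can be unbounded,
see \cite{CJ,Coll}.

\subsection{Methodology.}\label{method}

We apply the variational principle only to the vorticity in a fixed ball that
travels with the ring.
The idea of following the energy and impulse of a part of the flow comes from
\cite{ACJQ,AJY}.
To control them we construct a bounded weight, equal to $y$ near the ring, whose
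integral against the vorticity decreases because the ring outruns everything
else.
This is modelled on the monotonicity formulae of Martel and Merle \cite{MM} for
solitons.
The rate of decrease bounds every exchange of energy between the ring and its
surroundings, with a small constant.
Since the ball is fixed, concentration-compactness is not needed.

Far from the axis individual particles can be much faster than the ring.
However, neighbouring particles of the same sign mainly revolve about each other,
and this motion cancels when the Biot--Savart kernel is symmetrised, as in the
confinement estimates of \cite{ISG,Mar}.
What is left is the interaction of neighbouring particles of opposite signs, and
we show that it costs at most a multiple of $\eta^2$ per unit time.
Heuristically this term is genuine.
Two adjacent rings of circulations $\pm\eta$ and radius about $1/\eta$ can travel
at a speed of order one, so they might overtake the main ring repeatedly.
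We cannot exclude this.

\section{Preliminaries and Statements of Results.}

Throughout, $\zeta_0$ is a nontrivial non-negative bounded function on $\Pi$ with
bounded support, and $i_0>0$.

\subsection{Rearrangements.}

The right-continuous decreasing rearrangement on $(0,\infty)$ of an integrable
$f\ge0$, with respect to $\nu$, is denoted by $f^\Delta$.
Let $\sR(\zeta_0)$ consist of all $\zeta\ge0$ with $\zeta^\Delta=\zeta_0^\Delta$,
and let
\begin{align*}
\sW(\zeta_0)&=\Big\{0\le\zeta\in L^1(\Pi)\ \Big|\
\int_U\zeta\le\int_0^{\nu(U)}\zeta_0^\Delta
\mbox{ for all measurable } U\subset\Pi\Big\},\\
\sW(\zeta_0,\le i_0)&=\{\zeta\in\sW(\zeta_0)\mid I(\zeta)\le i_0\}.
\end{align*}
Both sets are convex and weakly closed in $L^2$; the first is the weak closure of
$\sR(\zeta_0)$, see Douglas \cite{RJD}.
If $\zeta\in\sW(\zeta_0)$ then $\|\zeta\|_p\le\|\zeta_0\|_p$ for
$1\le p\le\infty$.
If in addition $\zeta$ vanishes outside a set of measure $\ell$, then the
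Hardy--Littlewood--P\'olya inequality gives
\begin{equation}
\|\zeta\|_2^2\le\int_0^\ell(\zeta_0^\Delta)^2 .
\label{eqHLP}
\end{equation}
We call $\zeta$ a {\em curtailment} if $\zeta^\Delta=\zeta_0^\Delta1_{(0,\ell)}$
for some $\ell$.
Two curtailments with the same circulation are rearrangements of each other.
A function is {\em Steiner-symmetric} if it is even in $z$ and decreasing in
$|z|$.
Let $M_0$ be the supremum of $E$ on $\sW(\zeta_0,\le i_0)$; a {\em maximiser} is
an element of this set with energy $M_0$.

\subsection{Results.}\label{results}

The first theorem describes the rings.
It is close to the existence theory of \cite{GRB:VR}, and we include a proof
because we need bounds that are uniform over all maximisers.

\begin{theorem}[{\bf Existence}]\label{thm1}
Maximisers exist, and some of them have least circulation.
There is an $L_0>0$ such that every maximiser $\zeta$ is a curtailment with
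$I(\zeta)=i_0$ which, after a $z$-translation, is Steiner-symmetric and vanishes
for $\rho>L_0$.
Moreover $\zeta=\varphi(\sG\zeta-Wy)$ for some increasing function $\varphi$ and
some $W>0$.
\end{theorem}

Let $\Sigma_0$ be the set of maximisers of least circulation.
If all maximisers belong to $\sR(\zeta_0)$, which is the hypothesis made in
\cite{GRB:CS}, then $\Sigma_0$ is the set of all maximisers.

\medskip

\noindent
{\bf Definition.}
By a {\em solution} we mean the global solution of \eqref{eqV} whose initial value
$\xi(0)$ is bounded and has bounded support, see \cite{Dan,UY}.
It is transported by a $\nu$-preserving flow, has bounded support on bounded time
intervals and is continuous in time with values in $L^1$.

\medskip

None of our constants depends on the size of the support of $\xi(0)$.
We write $\dist_1$ for distance in $L^1(\Pi)$.

\begin{theorem}[{\bf Stability}]\label{thm2}
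For all $A>0$ and $\eps>0$ there is a $\delta>0$ with the following property.
Let $\xi$ be a solution with
\[
\|\xi(0)\|_\infty\le A, \qquad \dist_1(\xi(0),\Sigma_0)<\delta ,
\]
and let $\eta=\|\xi_-(0)\|_1$.
Call a time $t$ {\em stretched} if $\eta\|r\xi_-(t)\|_\infty>\delta$.
If $T>0$ and the stretched times in $[0,T]$ have measure at most
$\delta\eta^{-2}$, then
\begin{equation}
\dist_1(\xi(T),\Sigma_0)<\eps .
\label{eqS}
\end{equation}
In particular \eqref{eqS} holds\\
{\rm (i)} for all $T>0$, if $\xi(0)\ge0$;\\
{\rm (ii)} for $0<T\le\delta\eta^{-2}$, whatever the sign of $\xi(0)$;\\
{\rm (iii)} for all $T>0$, if the vorticity satisfies $r\xi(t)\ge-\delta/\eta$ for
all $t>0$.
\end{theorem}

The same holds for negative times, by the symmetry $(t,z)\mapsto(-t,-z)$.
Interpolation gives closeness in $L^p$ for every finite $p$.
Theorem \ref{thm1} is proved in Section \ref{exist} and Theorem \ref{thm2} in
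Section \ref{S4}.

\subsection{Estimates for the stream function and the energy.}

The function $F$ in \eqref{eqG} is positive and its derivative $F_s$ is negative.
It satisfies $F(s)\sim\frac12\log(1/s)$ as $s\to0$ and
$F(s)\sim\frac{\pi}{2}s^{-3/2}$ as $s\to\infty$, and these relations may be
differentiated, see Feng and \v{S}ver\'ak \cite{FS}.
Hence
\begin{equation}
F(s)\le C_\alpha s^{-\alpha}\quad(0<\alpha\le\tfrac32), \qquad
s|F_s(s)|\le C\min\{1,F(s)\}.
\label{eqF}
\end{equation}
With $s=d^2/(rr')$ define the symmetric kernels
\[
H=\frac{F_s(s)}{\pi\sqrt{rr'}}, \qquad
S=\frac{\sqrt{rr'}}{2\pi}\left(\frac12F(s)-sF_s(s)\right).
\]
Differentiating \eqref{eqG} gives $G_z=H(z-z')$ and $G_r=H(r-r')+S/r$.
Therefore $u[f]=\int K(\cdot,x')f'\rd\nu'$, where
\begin{equation}
K(x,x')=\frac{H}{r}\,(r-r',\,z'-z)+\frac{S}{r^2}\,(1,0).
\label{eqK}
\end{equation}

\begin{lemma}\label{lm1}
We have $H<0$, $G/2\le S\le CG$ and $|H|d^2\le C\min\{G,\sqrt{rr'}\}$.
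Moreover\\
{\rm (i)} $G\le Cr^2r'^2d^{-3}$ and $|G_z|\le CG/d$;\\
{\rm (ii)} $G\le Cr^{1+\alpha}d^{-\alpha}$ if $d<r/2$ and
$\alpha\in\{\frac13,\frac23\}$;\\
{\rm (iii)} $|K|\le Cr'^2d^{-3}$ if $r\le4d$;\\
{\rm (iv)} $|K|+G/r^2\le C/d$.
\end{lemma}

\begin{proof}
The first assertions, (i) and (ii) follow from \eqref{eqF}.
If $r\le4d$ then $|K|\le CG/r^2$, which gives (iii).
If $d\ge r/2$ then $r'\le3d$, so (iv) follows from (i) and (iii).
If $d<r/2$ then (iv) follows from (ii) and $|H|d^2\le Cr$.
\end{proof}

\begin{lemma}\label{lm2}
Suppose $\|f\|_1\le m$ and $\|f\|_\infty\le A$.
Then, for $x\in\Pi$,
\begin{align}
\int d^{-\alpha}|f'|\rd\nu'&\le Cm^{1-\alpha/2}\|rf\|_\infty^{\alpha/2}
\qquad(\alpha=\tfrac13,1), \label{b1}\\
\sG|f|&\le Cm^{2/3}A^{1/3}r^2, \label{b2}\\
r|u^r[f]|\le\int|G_z||f'|\rd\nu'&\le Cm^{1/3}A^{2/3}r^2, \label{b3}\\
|u[f]|&\le C\big(m^{2/3}A^{1/3}+(mAr)^{1/2}\big), \label{b4}\\
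\sG|f|&\le C\big(mr+m^{5/6}A^{1/6}r^{3/2}\big). \label{b5}
\end{align}
\end{lemma}

\begin{proof}
Suppose the set where a function $k\ge0$ exceeds $t$ has measure at most
$Ct^{-p}$ for all $t>0$, where $p>1$.
Then
\[
\int k|f|\le\int_0^\infty\min\{m,CAt^{-p}\}\rd t\le Cm^{1-1/p}A^{1/p}.
\]
Applying this with Lebesgue measure, to $r'f'$, gives \eqref{b1}.

For the other bounds we split $\Pi$ into the far region $d\ge r/2$ and the near
region $d<r/2$.
The set $\{d<h\}$ meets the far region in $\nu$-measure at most $Ch^3$, and the
near region in $\nu$-measure at most $Cr\min\{h,r\}^2$.

By Lemma \ref{lm1}, $G/r^2$ is at most $C/d$ in the far region and at most
$Cr^{-1/3}d^{-2/3}$ in the near region.
So we may take $k=G/r^2$ and $p=3$, which gives \eqref{b2}.
Similarly $|G_z|/r^2$ is at most $C/d^2$ in the far region and at most $C/(rd)$ in
the near region.
Since $r\min\{h,r\}^2\le(rh)^{3/2}$ we may take $p=3/2$, which gives \eqref{b3}.

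For \eqref{b4} use $|K|\le C/d$, with $p=3$ in the far region and \eqref{b1} in
the near region, where $r'\le2r$.
For \eqref{b5} use $G\le Cr$ in the far region, and Lemma \ref{lm1}(ii) with
\eqref{b1} in the near region.
\end{proof}

By \eqref{b2} we have $E\le CI$ on $\sW(\zeta_0)$, so $0<M_0<\infty$.
The next lemma says that a nearly maximal vorticity travels forwards at a definite
speed, and that a loss of impulse entails a proportionate loss of energy.

\begin{lemma}\label{lm3}
There are $c_0,c_1>0$ such that every $\zeta\in\sW(\zeta_0,\le i_0)$ with
$E(\zeta)\ge M_0/2$ satisfies
\[
\int\zeta\,u^z[\zeta]\ge c_0, \qquad E(\zeta)\le M_0-c_1\big(i_0-I(\zeta)\big).
\]
\end{lemma}

\begin{proof}
Since $H<0$ and $S\ge G/2$,
\begin{equation}
G_y+G_{y'}=-H\frac{(r-r')^2}{rr'}+S\left(\frac1{r^2}+\frac1{r'^2}\right)
\ge\frac G4\left(\frac1y+\frac1{y'}\right).
\label{eqpos}
\end{equation}
Hence $\int\zeta u^z[\zeta]\ge B(\zeta):=\int\zeta\,\sG\zeta/(4y)$.
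By \eqref{b5} we can choose $Y\ge1$, independently of $\zeta$, such that
$\int_{y>Y}\zeta\sG\zeta\le CY^{-1/4}i_0\le M_0/2$.
Then $B(\zeta)\ge M_0/(8Y)=:c_0$.

Let $\zeta_s$ be the translate of $\zeta$ by $s\ge0$ in the coordinate $y$.
It is a rearrangement of $\zeta$ with $I(\zeta_s)=I(\zeta)+s\|\zeta\|_1$, and
\eqref{eqpos} gives $E(\zeta_s)\ge E(\zeta)+\int_0^sB(\zeta_t)\rd t$.
Take $s=(i_0-I(\zeta))/\|\zeta\|_1$.
The bound $B\ge c_0$ applies to $\zeta_t$ for all $t\le s$, so
$M_0\ge E(\zeta)+c_0s$.
Thus we may take $c_1=c_0/\|\zeta_0\|_1$.
\end{proof}

\section{Existence of maximisers and first variation condition.}\label{exist}

\begin{lemma}\label{lm4}
As $\rho\to\infty$ we have $\sG\zeta/y\to0$, uniformly over Steiner-symmetric
$\zeta\in\sW(\zeta_0)$.
\end{lemma}

\begin{proof}
For large $r$ this follows from \eqref{b5}.
For large $|z|$, the part of $\zeta$ in the strip $|z'-z|<|z|^{1/2}$ has integral
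at most $C|z|^{-1/2}$ by Steiner symmetry.
By \eqref{b2} it contributes at most $C|z|^{-1/3}$ to $\sG\zeta/y$.
The rest contributes at most $C|z|^{-1/2}$, by Lemma \ref{lm1}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $r\ne r'$ the kernel $G$ is a strictly decreasing function of $|z-z'|$.
So Steiner symmetrisation preserves $\sW(\zeta_0,\le i_0)$ and, by the Riesz
inequality, does not decrease $E$.
Take a Steiner-symmetric maximising sequence that converges weakly in $L^2$.
By Lemma \ref{lm4},
\[
0\le E(\zeta)-E(\zeta1_{\{\rho<R\}})\le\int_{\rho>R}\zeta\,\sG\zeta\to0
\quad\mbox{as }R\to\infty,
\]
uniformly over Steiner-symmetric $\zeta\in\sW(\zeta_0,\le i_0)$.
On bounded sets $G$ is square-integrable, so $E$ is weakly continuous there.
Hence the weak limit is a maximiser.

Now let $\zeta$ be any maximiser and $\psi=\sG\zeta$.
Lemma \ref{lm3} gives $I(\zeta)=i_0$.
Equality must hold in the Riesz inequality for almost every pair of lines
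$r=\mbox{const}$.
By Lieb's description of the case of equality \cite[Lemma 3]{Lieb}, applied as in
\cite[Lemma 9(ii)]{GRB:CS}, the non-zero restrictions of $\zeta$ to these lines
are symmetric decreasing about a common value of $z$.
We translate this value to $0$.

Since $E$ is convex, $\zeta$ maximises $\int\psi\xi$ over
$\xi\in\sW(\zeta_0,\le i_0)$.
The supremum of $\int\psi\xi$ over $\sW(\zeta_0,\le i)$ is a finite concave
function of $i>0$; let $W$ be a supergradient at $i_0$.
Then, with $\Psi=\psi-Wy$,
\begin{equation}
\zeta\mbox{ maximises }\int\Psi\xi\mbox{ over }\xi\in\sW(\zeta_0)
\mbox{ with }I(\xi)<\infty .
\label{eqL}
\end{equation}
Take $\xi=\zeta_s$ and let $s\to0$, using \eqref{b4}.
We obtain $W\|\zeta\|_1\ge\int\zeta u^z[\zeta]\ge c_0$, so $W\ge c_1$.
By Lemma \ref{lm4} there is an $L_0$, independent of $\zeta$, such that $\Psi<0$
for $\rho>L_0$.
By \eqref{eqL}, $\zeta=0$ almost everywhere on $\{\Psi<0\}$.
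Also $\zeta=-r^{-2}\Psi_{zz}-\Psi_{yy}$ vanishes almost everywhere on each level
set of $\Psi$, because $\Psi\in W^{2,2}_{\rm loc}(\Pi)$.

For $t\ge0$ let $\mu(t)=\nu\{\Psi>t\}$.
There is a measure-preserving map $\pi:\{\Psi>0\}\to(0,\mu(0))$ with
$\Psi=\Psi_+^\Delta\circ\pi$, see \cite{Ryff}.
Let $\xi=\zeta_0^\Delta\circ\pi$, extended by zero, which is a curtailment.
For all $t\ge0$,
\[
\int_{\Psi>t}\zeta\le\int_0^{\mu(t)}\zeta_0^\Delta=\int_{\Psi>t}\xi .
\]
Integrating in $t$ and using \eqref{eqL} shows that equality holds for almost all
$t$, and then for all $t\ge0$ by right-continuity.
So $\zeta$ and $\xi$ have the same integral against every bounded function of
$\Psi$.
In particular $\xi$ also vanishes almost everywhere on each level set of $\Psi$.
It follows that $\xi=\varphi(\Psi)$, where $\varphi(t)=\zeta_0^\Delta(\mu(t))$ for
$t>0$ and $\varphi(t)=0$ for $t\le0$.
Thus $\int\zeta\xi=\int\xi^2$, while $\int\zeta^2\le\int\xi^2$ by \eqref{eqHLP}.
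Hence $\zeta=\xi$.

Finally, the Steiner-symmetric maximisers all vanish for $\rho>L_0$, so they form
a weakly compact set on which the circulation is weakly continuous.
The least circulation is therefore attained.
\end{proof}

Fix $\zeta_1\in\Sigma_0$ and let $\Gamma=\|\zeta_1\|_1$.
Since maximisers are curtailments, and elements of $\sW(\zeta_1)$ have circulation
at most $\Gamma$, we have
\begin{equation}
\Sigma_0\subset\sR(\zeta_1), \qquad
\mbox{every maximiser lying in }\sW(\zeta_1)\mbox{ belongs to }\Sigma_0 .
\label{eqSig}
\end{equation}

\section{Proof of the Stability Theorem}\label{S4}

We may assume that $A\ge\|\zeta_0\|_\infty$ and that $\eps$ is small.
The parameters will be chosen in this order: first a large length $L$, then $\eps$
small depending on $L$, and lastly $\delta<\eps$.
Positive constants $c,C$ depend only on $\zeta_0$, $i_0$ and $A$, whereas $C_L$
may also depend on $L$.
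We write $\theta$ for any quantity of the form
\[
\theta=CL^{-3}+C_L\eps^{1/3}.
\]
It can be made as small as we please by the choice of $L$ and then of $\eps$.

In Subsections \ref{frame}--\ref{energy}, $\xi$ is a solution satisfying the
initial hypotheses of Theorem \ref{thm2}, and we suppose that
\begin{equation}
\dist_1(\xi(t),\Sigma_0)\le\eps \qquad\mbox{for }0\le t\le T .
\label{eqboot}
\end{equation}
Note that $\xi_+$ and $\xi_-$ are each transported by the flow, and that
$\|\xi_-(t)\|_1=\eta<\delta$.

\subsection{The moving frame}\label{frame}

\begin{lemma}\label{lm5}
If $\eps$ is small there is a $C^1$ function $a$ on $[0,T]$ with
$c\le\dot a\le C$ and the following property.
Whenever $\zeta\in\Sigma_0$ and $\|\xi(t)-\zeta\|_1<2\eps$, the function $\zeta$
vanishes outside the half-disc of centre $(a(t),0)$ and radius $L_0+1$.
\end{lemma}

\begin{proof}
Let $z=b$ be the line of symmetry of such a $\zeta$.
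Two such maximisers at the same time have overlapping supports, so comparing their
first moments in $z$ shows that $b$ is determined to within $C\eps$.
Fix a smooth function $\omega$ with bounded support that equals $z$ for
$\rho\le L_0+2$, and let
\[
h(a,t)=\int\xi(t)\,\omega(z-a,r).
\]
For $|a-b|\le1$ we have $h=\Gamma(b-a)+O(\eps)$ and $h_a=-\Gamma+O(\eps)$.
So $h(\cdot,t)$ has exactly one zero $a(t)$ in this interval.
It satisfies $|a(t)-b|\le C\eps$ and does not depend on the choice of $\zeta$.

The same $\zeta$ serves at nearby times, so the implicit function theorem shows
that $a$ is $C^1$, with
\[
\dot a\int\xi\,\omega_z=\int\xi\,u\cdot\nabla\omega .
\]
By \eqref{b4}, $u-u[\zeta]=O(\eps^{1/2})$ on the support of $\omega(z-a,r)$.
Hence $\Gamma\dot a=\int\zeta u^z[\zeta]+O(\eps^{1/2})$, and the bounds for
$\dot a$ follow from Lemma \ref{lm3} and \eqref{b4}.
\end{proof}

From now on we replace $z$ by $z-a(t)$.
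For a Lipschitz function $\phi$, and with $f$ any of $\xi,\xi_+,\xi_-$, we have
\begin{equation}
\frac{\rm d}{{\rm d}t}\int f\phi=\int f\,(u-\dot ae_z)\cdot\nabla\phi ,
\qquad e_z=(1,0).
\label{eqtr}
\end{equation}
By Lemma \ref{lm5},
\begin{equation}
\int_{\rho>L_0+1}|\xi|\le2\eps, \qquad \|\xi\|_1\le C .
\label{eqout}
\end{equation}
We take $L\ge20(L_0+1)$ and define the symmetric set of {\em close pairs}
\[
\sN=\{(x,x')\mid r>2L,\ r'>2L,\ d<1\}.
\]
Let $v(x)$ be the integral of $K(x,x')\xi'$ over those $x'$ for which
$(x,x')\notin\sN$.

\begin{lemma}\label{lm6}
{\rm (i)} For $\rho\ge L/8$ we have $\sG|\xi|\le\theta y$ and $|v|\le\theta$.\\
{\rm (ii)} Let $X$ be a vector field that is $C^1$ for $r>2L-1$, and let
$\Lambda(x)$ be the supremum of $|\nabla X|+r^{-1/2}|X|$ over the unit disc
about $x$.
If $|f|\le|\xi|$ then
\[
\left|\iint_\sN X(x)\cdot K(x,x')\,ff'\right|
\le C\eps^{5/6}\int_{r>2L}\Lambda|f| .
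\]
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lm1}(i) and (iii), the vorticity in $\rho'\le L_0+1$ contributes
at most $CL^{-3}y$ to $\sG|\xi|$ and at most $CL^{-3}$ to $|v|$.
The rest contributes at most $C\eps^{2/3}y$ to $\sG|\xi|$, by \eqref{b2} and
\eqref{eqout}.
To bound its contribution to $v$ we use $|K|\le C/d$.
Points with $d\ge1$ contribute at most $C\eps$.
If $d<1$ and $(x,x')\notin\sN$ then $r'\le2L+1$, so by \eqref{b1} these points
contribute at most $C(\eps L)^{1/2}$.

(ii) By \eqref{eqK} and the symmetry of $H$ and $S$,
\[
X\cdot K(x,x')+X'\cdot K(x',x)
=H\,(r-r',z'-z)\cdot\left(\frac Xr-\frac{X'}{r'}\right)
+S\left(\frac{X^z}{r^2}+\frac{X'^z}{r'^2}\right).
\]
On $\sN$ we have $|H|d^2\le Cr$, $|X/r-X'/r'|\le Cd\Lambda/r$ and
$S\le Cr^{4/3}d^{-1/3}$.
So this expression is bounded by $C\Lambda(x)(1+r^{-1/6}d^{-1/3})$.
Integrate against $|f'|$ over $d<1$, using \eqref{eqout} and \eqref{b1} with
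$\alpha=\frac13$.
The result is at most $C\eps^{5/6}\Lambda(x)$.
\end{proof}

\subsection{The weights}

The first weight is a truncation of the impulse density.
Let
\[
\chi=\min\{1,(L/\rho)^{5/2}\}, \qquad \phi_1=y\chi, \qquad
w=\rho^{-1}\chi\,1_{\{\rho>L\}} .
\]
Then $\phi_1$ is bounded and
\begin{equation}
\nabla\chi=-\frac52\,w\,\frac x\rho, \qquad
\partial_z\phi_1=-\frac52\,yw\,\frac z\rho, \qquad
yw\le\frac12L^{5/2}\rho^{-3/2}.
\label{eqw}
\end{equation}
So $\phi_1$ increases with $z$ behind the ring but decreases ahead of it.
We correct this by a second weight, which vanishes near the ring and in a cone
behind it.

Choose smooth increasing functions $\beta$ and $\gamma$ such that
\begin{align*}
&\beta=0\mbox{ on }[-1,-\tfrac34], && \beta=1\mbox{ on }[-\tfrac12,1],\\
&\gamma=0\mbox{ on }[0,\tfrac14], && \dot\gamma(g)=g^{-3/2}\mbox{ for }g\ge\tfrac12 ,
\end{align*}
where a dot denotes the derivative.
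Define
\begin{gather*}
\Phi(x)=\beta(z/\rho)\,\gamma(\rho+z), \qquad \phi_2(x)=10L^2\Phi(x/L),\\
\phi_3(z,r)=\phi_2(z,r)-\phi_2(-z,r), \qquad q=\partial_z\phi_3 .
\end{gather*}
The functions $\phi_2$ and $\phi_3$ are smooth, are bounded by $C_L$ and vanish
for $\rho\le L/8$.
Also $\phi_2\ge0$, and $\phi_2=0$ for $z\le-3\rho/4$.

\begin{lemma}\label{lm7}
{\rm (i)} $|\nabla\phi_2|\le5\,\partial_z\phi_2\le5q$ and
$|\nabla\phi_3|\le5q$.\\
{\rm (ii)} $\partial_z\phi_1+\frac12\partial_z\phi_2\ge yw$ and
$-\partial_z\phi_1+\frac12q\ge yw$.\\
{\rm (iii)} $rq\le C_L$, and $q'\le C_Lq$ on $\sN$.\\
{\rm (iv)} Let $\Lambda_1,\Lambda_2,\Lambda_3$ be the functions $\Lambda$ of
Lemma \ref{lm6} for $X=y\nabla\chi$, $\nabla\phi_2$, $\nabla\phi_3$ respectively.
Then for $r>2L$,
\[
\Lambda_1\le Cyw, \qquad \Lambda_2\le C_L(yw+\partial_z\phi_2), \qquad
\Lambda_3\le C_Lq .
\]
\end{lemma}

\begin{proof}
With $g=\rho+z$ we have
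\[
\Phi_z=\dot\beta\gamma\,\frac{r^2}{\rho^3}+\beta\dot\gamma\,\frac g\rho, \qquad
\Phi_r=-\dot\beta\gamma\,\frac{zr}{\rho^3}+\beta\dot\gamma\,\frac r\rho .
\]
Where $\dot\beta\ne0$ we have $r\ge\rho/2$, and where $\beta\ne0$ we have
$g\ge\rho/4$.
Hence $|\Phi_r|\le4\Phi_z$, which gives (i).
The same observations show that, for $j=2,3$,
\begin{equation}
|\nabla\phi_j|\le C_L\big(\rho^{-1}1_{\{r\ge\rho/2\}}+\rho^{-3/2}\big), \qquad
|\nabla^2\phi_j|\le C_L\rho^{-2}.
\label{equp}
\end{equation}
If $\rho\ge1$ and $z\ge-\rho/2$ then $\Phi_z=g^{-1/2}/\rho\ge\frac12\rho^{-3/2}$.
So for $\rho\ge L$,
\begin{equation}
\partial_z\phi_2\ge5L^{5/2}\rho^{-3/2}\ge10\,yw\ \mbox{ if }z\ge-\rho/2, \qquad
q\ge5L^{5/2}\rho^{-3/2}\ge10\,yw .
\label{eqlow}
\end{equation}
By \eqref{eqw} we have $|\partial_z\phi_1|\le\frac52yw$ everywhere and
$\partial_z\phi_1\ge\frac54yw$ for $z\le-\rho/2$.
This proves (ii).

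From \eqref{equp} and \eqref{eqlow} we get $rq\le C_L$, and $|\nabla q|\le C_Lq$
for $\rho\ge L$.
This proves (iii).

The bound for $\Lambda_1$ follows from \eqref{eqw}.
By \eqref{equp}, $\Lambda_2$ and $\Lambda_3$ are at most $C_L\rho^{-3/2}$ for
$r>2L$.
In view of \eqref{eqlow} it remains to consider $\Lambda_2$ when $z<-\rho/2$.
If $z<-4\rho/5$ then $\Lambda_2=0$, since $\rho>40$.
Otherwise $r\ge3\rho/5$, and then $\rho^{-3/2}\le Cyw$.
\end{proof}

\subsection{The monotonicity formula}

Let $\lambda=\delta^{1/3}$ and define
\[
J=\int\xi\,\phi_1+\int\xi_+(\phi_2+\lambda\phi_3)+\int\xi_-\phi_3, \qquad
D=\int|\xi|\,yw .
\]
Let $\mathcal{T}$ be the set of stretched times.

\begin{lemma}\label{lm8}
If $L$ is large, and $\eps$ and $\delta$ are small depending on $L$, then almost
everywhere on $[0,T]$,
\[
\dot J\le-cD+C_L\delta^{-1/2}\eta^2\,1_{\mathcal{T}} .
\]
\end{lemma}

\begin{proof}
We compute $\dot J$ from \eqref{eqtr}.
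Put
\[
Q=\int\xi_+q, \qquad D_1=\int\xi_+\partial_z\phi_2+\lambda Q+\int\xi_-q .
\]
By Lemma \ref{lm7}(ii), the terms containing $\dot a$ add up to at most
\begin{equation}
-\dot a\left(D+\tfrac12D_1\right).
\label{eqdrift}
\end{equation}
It remains to estimate the terms containing $u$.
Here $u\cdot\nabla\phi_1=\chi\,u\cdot\nabla y+y\,u\cdot\nabla\chi$.

\medskip

\noindent
{\bf Exchange of impulse.}
Since $u\cdot\nabla y=-\psi_z$ and $G_z$ is antisymmetric,
\[
\int\xi\chi\,u\cdot\nabla y=-\iint_{\rho<\rho'}(\chi-\chi')\,G_z\,\xi\xi' .
\]
The integrand vanishes unless $\rho'>L$.
We use Lemma \ref{lm1}(i) in three cases.
If $\rho>L$ then $|\chi-\chi'|\le Cwd$, so $|(\chi-\chi')G_z|\le CwG$.
If $\rho\le L<\rho'\le2L$ then likewise $|(\chi-\chi')G_z|\le Cw'G$.
By Lemma \ref{lm6}(i) these two cases contribute at most $\theta D$.
If $\rho\le L$ and $\rho'>2L$ then
\[
|G_z|\le Cyy'\rho'^{-4}\le CL^{-3}y\,y'w' .
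\]
By \eqref{eqout} we have $\int_{\rho\le L}y|\xi|\le C+L^2\eps$, so this case also
contributes at most $\theta D$.

\medskip

\noindent
{\bf Pairs that are not close.}
The remaining terms are
\begin{equation}
\int\xi\,y\,u\cdot\nabla\chi+\int\xi_+u\cdot\nabla(\phi_2+\lambda\phi_3)
+\int\xi_-u\cdot\nabla\phi_3 .
\label{eqrest}
\end{equation}
The integrands vanish for $\rho<L/8$.
By Lemmas \ref{lm6}(i) and \ref{lm7}(i), the part $v$ of the velocity contributes
at most $\theta(D+D_1)$.

\medskip

\noindent
{\bf Close pairs that cancel.}
The rest of the velocity comes from close pairs.
We apply Lemma \ref{lm6}(ii) to the three terms of \eqref{eqrest}, with $f=\xi$,
$\xi_+$ and $\xi_-$ respectively.
By Lemma \ref{lm7}(iv) the total is at most $\theta(D+D_1)$.
This accounts for all close pairs in the first term, and for close pairs of the
same sign in the other two.

\medskip

\noindent
{\bf Close pairs of opposite signs.}
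By Lemma \ref{lm1}(iv) and Lemma \ref{lm7}(i) and (iii), what is left is at most
$C_LZ$, where
\[
Z=\iint_\sN\frac qd\;\xi_+\,\xi_-' .
\]
If $t\notin\mathcal{T}$ we integrate first in $x'$, and \eqref{b1} gives
\[
Z\le C\big(\eta\|r\xi_-\|_\infty\big)^{1/2}Q\le C\delta^{1/2}Q .
\]
For general $t$ we integrate first in $x$.
Let $m(x')$ be the integral of $\xi_+$ over those $x$ for which $(x,x')\in\sN$.
From \eqref{b1}, Lemma \ref{lm7}(iii) and the Cauchy--Schwarz inequality,
\begin{align*}
Z&\le C_L\int\xi_-\,q\,(rm)^{1/2}
\le C_L\left(\int\xi_-\,rq\right)^{1/2}\left(\int\xi_-\,qm\right)^{1/2}\\
&\le C_L\,\eta^{1/2}(\eta Q)^{1/2}\le\delta^{1/2}Q+C_L\delta^{-1/2}\eta^2 .
\end{align*}

Since $\delta^{1/2}Q\le\delta^{1/6}D_1$, the terms containing $u$ add up to at most
\[
\theta(D+D_1)+C_L\delta^{1/6}D_1+C_L\delta^{-1/2}\eta^2\,1_{\mathcal{T}} .
\]
As $\dot a\ge c$, the first two of these are absorbed by half of \eqref{eqdrift}
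when $\theta$ and $\delta$ are small.
\end{proof}

\subsection{The local energy}\label{energy}

Let $\chi_0$ be smooth, with $0\le\chi_0\le1$ and $|\nabla\chi_0|\le C/L$, equal
to $1$ for $\rho\le2L$ and to $0$ for $\rho\ge3L$.
Put $\sigma=\chi_0\xi$.

\begin{lemma}\label{lm9}
Almost everywhere on $[0,T]$ we have
$\left|\frac{\rm d}{{\rm d}t}E(\sigma)\right|\le\theta D$.
\end{lemma}

\begin{proof}
Write $f=\xi-\sigma$ and $\psi^\sigma=\sG\sigma$.
The velocity $u[f]$ at the origin has the form $Ue_z$.
We differentiate $E(\sigma)$ along particle paths, which is legitimate because
$\nabla G$ is locally integrable.
Using $u[\sigma]\cdot\nabla\psi^\sigma=0$ and $\int\sigma\psi^\sigma_z=0$, we find
\[
\frac{\rm d}{{\rm d}t}E(\sigma)
=\int\xi\,\psi^\sigma(u-\dot ae_z)\cdot\nabla\chi_0
+\int\sigma\,(u[f]-Ue_z)\cdot\nabla\psi^\sigma .
\]
The first integrand is supported in $2L\le\rho\le3L$.
There $|\nabla\chi_0|\le Cw$ and $|\psi^\sigma|\le\theta y$, while
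$|u|\le\theta$ by Lemma \ref{lm1}(iii), \eqref{b4} and \eqref{eqout}.
So the first integral is at most $\theta D$ in absolute value.

We split the second integral at $\rho=L$.
For $L<\rho\le3L$ we use \eqref{b3}, \eqref{b4} and $\|f\|_1\le2\eps$ to obtain
\[
|(u[f]-Ue_z)\cdot\nabla\psi^\sigma|
=r\,\big|u^r[f]\,u^z[\sigma]-(u^z[f]-U)\,u^r[\sigma]\big|
\le C_L\eps^{1/3}r^2\le\theta\,yw .
\]
So this region contributes at most $\theta D$.

Now let $\rho\le L$ and $\rho'\ge2L$.
Regarded as a vector field on $\RR^3$, $K(\cdot,x')$ is the velocity induced by a
circular filament, so it is harmonic in the ball of radius $\rho'$ about the
origin.
By Lemma \ref{lm1}(iii) it is bounded by $Cy'\rho'^{-3}$ on the ball of radius
$3\rho'/4$.
The interior gradient estimate for harmonic functions gives
\[
|K(x,x')-K(0,x')|\le C\rho\,y'\rho'^{-4}\le C\rho L^{-3}y'w' .
\]
Hence $|u[f]-Ue_z|\le C\rho L^{-3}D$ for $\rho\le L$.
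By \eqref{b4} and \eqref{eqout},
\[
\int_{\rho\le L}\rho\,|\sigma|\,|\nabla\psi^\sigma|\le C+C_L\eps ,
\]
so this region also contributes at most $\theta D$.
\end{proof}

\begin{lemma}\label{lm10}
Let $L$, $\eps$ and $\delta$ be as in Lemma \ref{lm8}, and suppose that
$\mathcal{T}\cap[0,T]$ has measure at most $\delta\eta^{-2}$.
Then $\tau=\xi_+(T)1_{\{\rho<L\}}$ satisfies
\[
I(\tau)\le i_0+C_L\delta^{1/3}, \qquad
E(\tau)\ge M_0-\theta\big(i_0-I(\tau)\big)-C_L\delta^{1/3}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lm5}, $\xi(0)$ is within $\delta$ in $L^1$ of a maximiser supported
in $\rho\le L_0+1$.
On this set $\phi_1=y$, $\phi_2=\phi_3=0$ and $\chi_0=1$.
As the weights are bounded, and by \eqref{b2},
\[
J(0)\le i_0+C_L\delta, \qquad E(\sigma(0))\ge M_0-C_L\delta .
\]
Let $P=\int_{\rho>L}\xi_+(T)\phi_1\ge0$.
Since $\phi_2\ge0$ and $\eta<\delta$ we have $J(T)\ge I(\tau)+P-C_L\delta^{1/3}$.
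Integrating the inequality of Lemma \ref{lm8} therefore gives
\begin{equation}
P+c\int_0^TD\rd t\le i_0-I(\tau)+C_L\delta^{1/3},
\label{eqflux}
\end{equation}
which contains the first assertion.

At time $T$, positivity of $G$ gives
$E(\sigma)\le E(\sigma_+)+E(\sigma_-)\le E(\sigma_+)+C_L\delta$.
By Lemma \ref{lm6}(i),
\[
E(\sigma_+)-E(\tau)\le\int(\sigma_+-\tau)\,\sG\sigma_+
\le\theta\int_{L<\rho<3L}y\,\xi_+\le\theta P .
\]
Together with Lemma \ref{lm9} this yields
\[
E(\tau)\ge M_0-\theta\left(P+c\int_0^TD\rd t\right)-C_L\delta ,
\]
and the second assertion follows from \eqref{eqflux}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Fix $L$, and then any sufficiently small $\eps$, so that the preceding lemmas apply
and the number $\theta$ in Lemma \ref{lm10} satisfies
\[
\theta<c_1, \qquad \theta\,i_0\le M_0/2 .
\]
Suppose that no $\delta$ has the required property.
Then there are numbers $\delta_n\to0$ and solutions $\xi_n$ that satisfy the
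hypotheses with $\delta=\delta_n$ but violate \eqref{eqS}.
Let $T_n$ be the first time at which
\begin{equation}
\dist_1(\xi_n(T_n),\Sigma_0)=\eps .
\label{eqexit}
\end{equation}
Then \eqref{eqboot} holds on $[0,T_n]$, and Lemma \ref{lm10} provides functions
$\tau_n$.
These are bounded by $A$ and supported in $\rho\le L$.
So along a subsequence $\tau_n\to\tau$ weakly in $L^2$, with
$E(\tau_n)\to E(\tau)$ and $I(\tau_n)\to I(\tau)$.

Because the flow preserves $\nu$, and by \eqref{eqSig}, every measurable set $U$
satisfies
\[
\int_U\tau_n\le\int_0^{\nu(U)}\zeta_1^\Delta+\delta_n .
\]
Hence $\tau\in\sW(\zeta_1)\subset\sW(\zeta_0)$.
By Lemma \ref{lm10},
\[
I(\tau)\le i_0, \qquad E(\tau)\ge M_0-\theta\big(i_0-I(\tau)\big)\ge M_0/2 .
\]
On the other hand Lemma \ref{lm3} gives $E(\tau)\le M_0-c_1(i_0-I(\tau))$.
Since $\theta<c_1$ we conclude that $I(\tau)=i_0$ and $E(\tau)=M_0$.
By \eqref{eqSig}, $\tau\in\Sigma_0\subset\sR(\zeta_1)$.

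Next, $\xi_n(0)$ differs from a rearrangement of $\zeta_1$ by at most $\delta_n$ in
$L^1$ and at most $2A$ in $L^\infty$.
Therefore
\[
\|\tau_n\|_2\le\|\xi_n(0)\|_2\to\|\zeta_1\|_2=\|\tau\|_2 .
\]
So $\tau_n\to\tau$ strongly in $L^2$, and also in $L^1$ because the supports lie in
a fixed bounded set.
Finally, $\tau_n$ is the restriction of $\xi_n(T_n)$ to a set, so in the moving
frame
\[
\|\xi_n(T_n)-\tau_n\|_1=\|\xi_n(0)\|_1-\|\tau_n\|_1\to\Gamma-\Gamma=0 .
\]
Thus $\xi_n(T_n)\to\tau$ in $L^1$ in the moving frame.
Since $\Sigma_0$ is invariant under $z$-translations, this contradicts
\eqref{eqexit}.
\qedsymbol

\bigskip

\noindent
{\bf Remark.}
If $\xi(0)\ge0$ then \eqref{eqboot}, and hence \eqref{eqflux}, holds for every $T$.
So in the moving frame the wake satisfies the integrated decay estimate
\[
\int_0^\infty\!\!\int_{\rho>L}\frac{r^2}{\rho^{7/2}}\;\xi\rd\nu\rd t<\infty .
\]

\bigskip

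\noindent
{\bf Examples.}

1. Let $\zeta_0=\xi_H=1_{\{\rho<1\}}$ be Hill's vortex and let $i_0=I(\xi_H)$.
Choi \cite[Theorem 3.2]{Choi} showed that, among characteristic functions with
impulse $i_0$ whose circulation does not exceed a sufficiently large bound, the
energy is maximised exactly by the $z$-translates of $\xi_H$.
By Theorem \ref{thm1} our maximisers belong to this class, and their energy is at
least $E(\xi_H)$.
So $\Sigma_0$ consists of the translates of $\xi_H$, and Theorem \ref{thm2} gives
the result stated in the Introduction.

2. If $\zeta_0$ is any characteristic function and $i_0$ is arbitrary, the
maximisers are rings of uniform relative vorticity of the type considered in
\cite{FT}.
Whenever the maximiser is unique up to translation, Theorem \ref{thm2} is a
stability theorem for the individual ring.
For uniqueness results near Hill's vortex and for thin rings see
\cite{CQYZZ,CQZZ,QZ}.

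\end{document}
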